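\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Pf}{{\bf Proof. }}
\newcommand{\bl}{\blacksquare}
\newcommand{\h}{\mathscr H}
\newcommand{\K}{\mathscr K}
\newcommand{\M}{\mathscr M}
\newcommand{\LL}{\mathscr L}
\newcommand{\Q}{\mathscr Q}
\newcommand{\X}{\mathscr X}
\newcommand{\EU}{{\rm EUC}}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\ri}{{\rm i}}
\newcommand{\rd}{{\rm d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\trace}{\operatorname{trace}}

\begin{document}

\title[Bi-invariant subspaces and relatively compact perturbations]{Bi-invariant subspaces of essentially unitary contractions and relatively compact perturbations of self-adjoint operators}
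\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be an invertible contraction on Hilbert space with $I-T^*T$ compact. We prove that $T$ and $T^{-1}$ are simultaneously triangularizable. Nothing is assumed about the spectrum of $T$ or the decay of the singular values of $I-T^*T$. We also show that, on each vector, weak limits of almost bi-invariant projections are approximated by averages of bi-invariant ones. It follows that an operator has a nontrivial invariant subspace whenever $I-T^*T$ is compact and semidefinite of either sign, and that the resolvents of a relatively compact dissipative perturbation of any self-adjoint operator are simultaneously triangularizable. The proof combines the second variation in a farthest point problem with a trace formula.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

This paper is about invariant subspaces of operators obtained from self-adjoint or unitary ones by compact or relatively compact perturbations.

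We first recall the classical situation. Let $A$ and $K$ be bounded self-adjoint operators and let $L=A+\ri K$. If $K$ is of trace class, the theory of Liv\v sic \cite{Li} gives a triangular form for $L$. Matsaev \cite{Ma} showed that $L$ still has nontrivial invariant subspaces if the singular values of $K$ satisfy
\begin{equation}\label{mats}
\sum_{n\ge1}\frac{s_n(K)}n<\infty .
\end{equation}
There is a parallel theory for operators close to unitary ones, see \cite{GK} and \cite{SNF}. Condition \eqref{mats} bounds the growth of the resolvent well enough to cut the spectrum into pieces. For a general compact $K$ this tool is not available.

Two results require no rate of decay. By the work of Lomonosov \cite{Lo} and Simoni\v c \cite{Si}, an operator with compact imaginary part has nontrivial invariant {\it real} subspaces; see also \cite{LS}. Brown, Chevreau and Pearcy \cite{BCP} proved that a contraction $T$ whose spectrum contains the unit circle $\T$ has a nontrivial invariant subspace. Their theorem does not apply if the spectrum is an arc, and it does not give invariance under $T^{-1}$.

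Subspaces invariant under both $T$ and $T^{-1}$ are called {\it bi-invariant}. They are the natural objects for unbounded operators, since under the Cayley transform they correspond to invariance under the resolvents in both half-planes. Their existence is delicate already for bilateral weighted shifts, see \cite{EV}.

The general invariant subspace problem on Hilbert space has recently been solved in the negative \cite{Cl}; see \cite{E1} for an exposition and \cite{E2} for contractions of spectral radius one. For recent positive results on finite rank and trace class perturbations, see \cite{GG} and \cite{GJWZ}.

Our starting point is the paper \cite{AP}, in which Aleksandrov and Peller study relatively bounded and relatively trace class perturbations of a self-adjoint operator, and the Lifshits--Krein trace formula for the latter. We consider perturbations that are merely relatively compact. They need not be symmetric, but their imaginary part has a definite sign. The sign by itself produces trace class operators and a trace formula, and this will replace \eqref{mats}.

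The main result is Theorem \ref{main}:

\medskip

{\it If $T$ is an invertible contraction and $I-T^*T$ is compact, then there is a maximal chain of subspaces, each of which is invariant under both $T$ and $T^{-1}$.}

\medskip

The spectrum of $T$ may be the whole circle. Hence the theorem also gives invariant subspaces for norm increasing operators with $T^*T-I$ compact (Corollary \ref{sign}), and it applies to perturbations of arbitrary unbounded self-adjoint operators (Theorem \ref{relcomp}). We derive it from a stronger statement, Theorem \ref{hull}, which compares almost bi-invariant subspaces with bi-invariant ones.

In \S\,\ref{coup} we describe weak limits of almost bi-invariant projections in terms of bi-invariant subspaces of $T\oplus U$, where $U$ is unitary. In \S\,\ref{far} we select an extremal such subspace and obtain an operator inequality from the second variation. The trace formula is proved in \S\,\ref{tr}. It is used in \S\,\ref{test} to build test operators, and in \S\,\ref{contr} these show that $U$ plays no part in the extremal solution. The main results are deduced in \S\,\ref{bi} and \S\,\ref{rel}. Examples are given in \S\,\ref{ex}.

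Several ingredients have a history. Weak limits of finite-dimensional invariant projections go back to Aronszajn and Smith \cite{AS}. The auxiliary operator $U$ corresponds to the failure of regularity of a factorization of the characteristic function, see \cite[Ch.~VII]{SNF}. The idea of removing such a failure by passing to extreme points belongs to the approach of de Branges and Rovnyak \cite{dBR}, and extremal problems are also central in Lomonosov's method \cite{Lo}, \cite{Si}. The proof of absolute continuity in \S\,\ref{tr} is the positive commutator argument of Putnam \cite{Pu} and Kato \cite{Ka}.

All Hilbert spaces are complex and all subspaces are closed. We write $P_\LL$ for the orthogonal projection onto $\LL$, $\|\cdot\|_2$ for the Hilbert--Schmidt norm, and $m$ for normalized Lebesgue measure on $\T$. A function is identified with the operator of multiplication by it. We often use the following elementary fact: if $X^*X\le Y^*Y$, then $X=SY$ for a contraction $S$.

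\section{\bf Essentially unitary contractions and their couplings}\label{coup}

{\bf Definition.} We denote by $\EU$ the class of invertible contractions $T$ for which $I-T^*T$ is compact.

\medskip

Let $T\in\EU$ act on $\h$. In the polar decomposition $T=V|T|$ the operator $V$ is unitary and $I-|T|$ is compact. Hence $T-V$ is compact and $T^*\in\EU$. A subspace $\LL$ is bi-invariant if and only if $T\LL=\LL$. In this case $T|\LL\in\EU$, and $\LL^\perp$ is bi-invariant for $T^*$.

\medskip

{\bf Definition.} A {\it coupling} for $T$ consists of a Hilbert space $\K$, possibly zero, a unitary operator $U$ on $\K$, and a bi-invariant subspace $\M\subset\h\oplus\K$ of $T\oplus U$. We write
\begin{equation}\label{P}
P=P_\M=\begin{pmatrix}Q&B^*\\B&R\end{pmatrix}.
\end{equation}
Let $\Q(T)$ be the set of operators $Q$ that arise from couplings. For $e\in\h$, put
$$
\X_e=\{Qe:~Q\in\Q(T)\}.
$$

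Since $P^2=P$, we have $BB^*=R-R^2$. Taking $\K=\{0\}$ shows that $P_\LL\in\Q(T)$ for every bi-invariant subspace $\LL$ of $T$.

\begin{lem}\label{ultra}
Let $T\in\EU$, let $U_n$ be unitary operators on $\K_n$, and let $P_n$ be orthogonal projections on $\h\oplus\K_n$ such that
$$
\|(I-P_n)(T\oplus U_n)^{\pm1}P_n\|\to0 .
$$
Then the weak limit of the upper left corners of $P_n$ along any free ultrafilter $\omega$ belongs to $\Q(T)$. In particular, each $\X_e$ is closed and bounded.
\end{lem}

\Pf Form the Hilbert space ultraproduct of the spaces $\h\oplus\K_n$ along $\omega$. It contains $\h$ as the space of constant sequences. Let $\K$ be the orthogonal complement of $\h$. The unitary operator $(V\oplus U_n)_\omega$ maps $\h$ onto itself, so it equals $V\oplus U$ with $U$ unitary on $\K$.

A vector in $\K$ is represented by a bounded sequence whose components in $\h$ tend weakly to zero along $\omega$. Since $T-V$ is compact, $((T-V)\oplus0)_\omega$ vanishes on $\K$. Therefore $(T\oplus U_n)_\omega=T\oplus U$. The operator $(P_n)_\omega$ is an orthogonal projection whose range is bi-invariant for $T\oplus U$, and its upper left corner is the weak limit in question. $\bl$

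\begin{lem}\label{nonscalar}
If $T\in\EU$ is not unitary and $\dim\h\ge3$, then $\Q(T)$ contains a nonscalar operator.
\end{lem}

\Pf Fix orthonormal vectors $e_1,e_2,e_3$. Choose unitary operators $V_n$ with finite spectrum, and invertible operators $C_n$ with $I-C_n$ of finite rank, such that $V_n\to V$ and $C_n\to|T|$ in norm. Put $T_n=V_nC_n$. Then $T_n^{\pm1}\to T^{\pm1}$ in norm.

The smallest $V_n$-invariant subspace $\h_n$ containing $e_1,e_2,e_3$ and the range of $I-C_n$ is finite-dimensional and invariant under $T_n$. Take a complete flag of $T_n$-invariant subspaces $\LL$ of $\h_n$. Being finite-dimensional, they are invariant under $T_n^{-1}$ too. Along the flag, $\sum_{i=1}^3\|P_\LL e_i\|^2$ increases from $0$ to $3$ in steps of size at most $1$. Let $P_n$ be the projection onto a member for which this sum lies in $[1,2]$. Lemma \ref{ultra} gives $Q\in\Q(T)$ with $1\le\sum_i(Qe_i,e_i)\le2$.

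Suppose that $Q=tI$. Then $0<t<1$. The upper left corner of the identity $(I-P)(T\oplus U)^{\pm1}P=0$ reads
$$
t(1-t)T^{\pm1}=B^*U^{\pm1}B .
$$
Thus $T^{-1}=T^*$, contrary to the hypothesis. $\bl$

\section{\bf Farthest points and the second variation}\label{far}

Let $\mu$ be a finite positive Borel measure on $\T$. On $L^2(\mu)$, let $U$ be multiplication by the independent variable $\zeta$ and let $J\f=\bar\f$. Note that $JUJ=U^*$. With an operator $R$ on $L^2(\mu)$ such that $0\le R\le I$ we associate the operators
\begin{gather*}
\G_1=I-R,\qquad\G_2=JRJ,\qquad\G=\G_1+\G_2,\\
\D_j=\G_j-U^*\G_jU,\qquad\D=\D_1+\D_2,\\
Z=\G-\G_1^2-\G_2^2=(R-R^2)+J(R-R^2)J.
\end{gather*}
Thus $0\le Z\le\G\le2I$.

\medskip

{\bf Definition.} We call $R$ {\it critical} if the following three conditions hold:

\medskip

(A) there is $c\in(0,1]$ such that $c\,\G_j\le U^*\G_jU\le\G_j$ for $j=1,2$;

(B) $\D\le\G^{1/2}C\G^{1/2}$ for a positive compact operator $C$;

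(C) there is a real Borel function $\rho$ such that the functions $\theta_t=\exp(-\ri t\rho)$ satisfy
$$
(\G\theta_t\f,\theta_t\f)+\int_0^t(Z\theta_s\f,\theta_s\f)\,\rd s\le(\G\f,\f),\qquad\f\in L^2(\mu),\quad t\ge0.
$$

\begin{thm}\label{variation}
Let $T\in\EU$ and $e,y\in\h$. Suppose that $x$ is a point of $\X_e$ at maximal distance from $y$. Then either $x=P_\LL e$ for a bi-invariant subspace $\LL$ of $T$, or there exists a critical operator $R$ with $R\ne R^2$.
\end{thm}

\Pf Take a coupling with $Qe=x$, and write $P(e\oplus0)=x\oplus f$.

Suppose that $f=0$, and let $\LL$ be the closed span of the vectors $T^nx$, $n\in\mathbb Z$. Then $\LL\oplus\{0\}\subset\M$ and $(e-x)\oplus0\perp\M$. Hence $x=P_\LL e$.

Now let $f\ne0$. Replace $\M$ by the closed span of the vectors $T^nx\oplus U^nf$, and $\K$ by the closed span of the vectors $U^nf$, $n\in\mathbb Z$. This gives another coupling, and the projection of $e\oplus0$ is still $x\oplus f$. By the spectral theorem we may assume that $\K=L^2(\mu)$, that $U$ is multiplication by $\zeta$, and that $f=1$. Let $B$ and $R$ be given by \eqref{P} for this coupling. Since $Be=1$, we have $R-R^2=BB^*\ne0$. We show that $R$ is critical.

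\medskip

{\it Conditions} (A) {\it and} (B). Let $d(\f)$ be the distance from $0\oplus\f$ to $\M$, so that $d(\f)^2=(\G_1\f,\f)$. The contraction $T\oplus U$ maps $\M$ onto $\M$, whence $d(U\f)\le d(\f)$. For the opposite direction, put
$$
\xi=(I-P)(0\oplus U\f)=(-B^*U\f)\oplus\G_1U\f .
$$
Then $\|\xi\|=d(U\f)$, and $(T\oplus U)^{-1}\xi$ differs from $0\oplus\f$ by an element of $\M$. Hence $d(\f)\le\|(T\oplus U)^{-1}\xi\|$. This proves (A) for $j=1$ with $c=\|T^{-1}\|^{-2}$. It also gives
$$
(\D_1\f,\f)\le\|(T\oplus U)^{-1}\xi\|^2-\|\xi\|^2=\big(((TT^*)^{-1}-I)B^*U\f,B^*U\f\big).
$$
The operator $(TT^*)^{-1}-I$ is positive and compact. Since $\|B^*U\f\|\le\|\xi\|\le d(\f)$, we can write $B^*U=S\G_1^{1/2}$ with $\|S\|\le1$. So $\D_1\le\G_1^{1/2}C_1\G_1^{1/2}$ with $C_1$ positive and compact.

The same argument applies to the bi-invariant subspace $\M^\perp$ of $T^*\oplus U^*$. It gives
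$$
cR\le URU^*\le R,\qquad R-URU^*\le R^{1/2}\widetilde CR^{1/2}
$$
with $\widetilde C$ positive and compact. Conjugating by $J$, we get (A) for $j=2$ and $\D_2\le\G_2^{1/2}C_2\G_2^{1/2}$, where $C_2=J\widetilde CJ$. Finally, $\G_j^{1/2}=S_j\G^{1/2}$ with $\|S_j\|\le1$, so (B) holds with $C=\sum_jS_j^*C_jS_j$.

\medskip

{\it Condition} (C). Let $\psi\in L^\infty(\mu)$ be real. For small real $s$, put $w=1+s\psi$ and $\M_s=(I\oplus w^{1/2})\M$. This is a bi-invariant subspace of $T\oplus U$. The projection of $e\oplus0$ onto it has the form $x_s\oplus w^{1/2}\f_s$, where $x_s\oplus\f_s\in\M$ and $x_s\in\X_e$. Orthogonality means that $(x_s-e)\oplus w\f_s\perp\M$. Applying $P$, we obtain
$$
x_s=x-sB^*(\psi\f_s),\qquad\f_s=1-sR(\psi\f_s).
$$
Therefore $\f_s=1-sR\psi+O(s^2)$ and
$$
x_s-x=-sB^*\psi+s^2B^*(\psi R\psi)+O(s^3).
$$
Put $h=B(x-y)$. By the maximality of $\|x-y\|$,
$$
0\ge\|x_s-y\|^2-\|x-y\|^2=-2s\re(\psi,h)+s^2\big(2\re(\psi R\psi,h)+\|B^*\psi\|^2\big)+O(s^3).
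$$
The linear term must vanish for every real $\psi$. Thus $h=\ri\rho$ for a real $\rho\in L^2(\mu)$. The quadratic term shows that the Hermitian quadratic form
$$
q(\f)=2\re(R\f,\ri\rho\f)+((R-R^2)\f,\f),\qquad\f\in L^\infty(\mu),
$$
is nonpositive on real functions. By the parallelogram identity,
$$
q(\f)+q(\bar\f)=2q(\re\f)+2q(\im\f)\le0,\qquad\f\in L^\infty(\mu).
$$

Let $\f\in L^\infty(\mu)$ and $\chi_t=\theta_t\f$. Since $\rho\in L^2(\mu)$, the map $t\mapsto\chi_t$ is continuously differentiable in $L^2(\mu)$, with derivative $-\ri\rho\chi_t$. We have
$$
(\G\chi_t,\chi_t)=\|\f\|^2-(R\chi_t,\chi_t)+(R\bar\chi_t,\bar\chi_t),
$$
and so
$$
\frac{\rd}{\rd t}(\G\chi_t,\chi_t)=q(\chi_t)+q(\bar\chi_t)-(Z\chi_t,\chi_t)\le-(Z\chi_t,\chi_t).
$$
Integration gives (C) for bounded $\f$, and the general case follows by density. $\bl$

\medskip

The next three sections exclude the second alternative of Theorem \ref{variation}. Roughly speaking, (B) says that multiplication by $\zeta$ changes the form of $\G$ slowly where $\G$ is small, while (C) says that multiplication by $\theta_t$ decreases it at a definite rate. We want to compare the two by approximating $\theta_t$ with trigonometric polynomials. As $\theta_t$ is only measurable, this requires test vectors that do not concentrate on small subsets of $\T$. The trace formula will provide them.

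\section{\bf A trace formula}\label{tr}

We first reduce the problem to Lebesgue measure.

\begin{lem}\label{reduction}
Let $R$ be critical. There is a Borel set $E\subset\T$ such that $L^2(\mu|E)$ reduces $R$, the part of $R$ in the orthogonal complement is a projection, and $\mu|E$ is absolutely continuous. Moreover, on $L^2(\mu|E)$,
\begin{equation}\label{limits}
\lim_{n\to+\infty}U^{-n}\G_jU^n=0,\qquad\lim_{n\to-\infty}U^{-n}\G_jU^n=I,\qquad j=1,2,
\end{equation}
in the strong operator topology.
\end{lem}

\Pf By (A), the operators $U^{-n}RU^n$ increase with $n$. Their strong limits as $n\to\pm\infty$ commute with $U$. Hence they are multiplications by functions $r_\pm$, and $0\le r_-\le R\le r_+\le1$. Also,
$$
U^{-n}\G_2U^n=JU^nRU^{-n}J\to r_\mp\qquad\text{as }n\to\pm\infty .
$$
Apply (C) with $t=1$ to $U^n\f$ and let $n\to+\infty$. The limits of $U^{-n}\G U^n$ and $U^{-n}ZU^n$ commute with each $\theta_s$, so dominated convergence gives
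$$
\int\big(r_+(1-r_+)+r_-(1-r_-)\big)|\f|^2\,\rd\mu\le0.
$$
Thus $r_\pm$ take only the values $0$ and $1$. Put $E=\{r_-=0,\ r_+=1\}$. Then $0\le R-r_-\le1_E$. This proves everything except absolute continuity.

Restrict all operators to $L^2(\mu|E)$. By \eqref{limits},
\begin{equation}\label{smooth}
\sum_{n\in\mathbb Z}\|\D^{1/2}U^n\f\|^2=2\|\f\|^2 .
\end{equation}
If $\chi=\D^{1/2}\chi_0$, it follows that $\sum_n|(U^n\chi,\chi)|^2\le2\|\chi_0\|^2\|\chi\|^2$. So the measure $|\chi|^2\rd\mu$ has square summable Fourier coefficients and is absolutely continuous. Let $E_0\subset E$ and $m(E_0)=0$. Then every $U^n1_{E_0}$ is orthogonal to the range of $\D^{1/2}$, and \eqref{smooth} yields $\mu(E_0)=0$. $\bl$

\medskip

Conditions (A)--(C) pass to $L^2(\mu|E)$. We may remove from $E$ the set where the density of $\mu|E$ vanishes. Multiplication by the square root of the density then maps $L^2(\mu|E)$ unitarily onto $L^2(E)=L^2(E,m)$, and it commutes with $J$ and with multiplications. So if there is a critical operator that is not a projection, then the following holds.

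\medskip

(H) {\it There is a critical operator on $L^2(E)$, where $m(E)>0$, that satisfies \eqref{limits}.}

\medskip

For an operator $Y$ on $L^2(E)$ we write $Y'=U^*YU$.

\begin{lem}\label{trace}
Let $Y$ be a bounded operator on $L^2(E)$ such that $U^{-n}YU^n$ converges weakly to multiplication by $y_\pm$ as $n\to\pm\infty$. If $Y'-Y$ is positive or of trace class, then
\begin{equation}\label{tf}
\trace(Y'-Y)=\int_E(y_+-y_-)\,\rd m .
\end{equation}
In particular, $Y'-Y$ is of trace class in both cases.
\end{lem}

\Pf Extend $Y'-Y$ by zero to $L^2(\T)$ and compute the trace in the basis $\{\zeta^n\}$. The $n$th diagonal entry is $a_{n+1}-a_n$, where $a_n=(U^{-n}YU^n1_E,1_E)$. The sum telescopes. $\bl$

\section{\bf The construction of test operators}\label{test}

In this section we assume (H). For $0<\e\le1$, put
$$
F_\e=(\e I+\G)^{-1},\qquad u_\e=F_\e\D^{1/2}.
$$

\begin{lem}\label{u}
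Let $\kappa=\frac23c\,m(E)$. The following estimates hold:

{\rm(a)} $\|gu_\e\|_2\le\e^{-1/2}\|g\|_{L^2(E)}$ for $g\in L^\infty(E)$;

{\rm(b)} $\kappa\le\e\|u_\e\|_2^2\le1$;

{\rm(c)} $\|\G_ju_\e\|_2\le4$ for $j=1,2$.
\end{lem}

\Pf We omit the subscript $\e$. Since $F'=(\e I+\G-\D)^{-1}$, the resolvent identity gives
$$
F'-F=F\D F+F\D F'\D F=u\big(I+\D^{1/2}F'\D^{1/2}\big)u^* .
$$
By (A), $\D\le(c^{-1}-1)\G'$, and so $\|\D^{1/2}F'\D^{1/2}\|\le c^{-1}-1$. Therefore
\begin{equation}\label{uu}
uu^*\le F'-F\le c^{-1}uu^* .
\end{equation}
Formula \eqref{tf} for $Y=gF\bar g$ reads
$$
\trace\big(g(F'-F)\bar g\big)=\Big(\frac1\e-\frac1{2+\e}\Big)\int_E|g|^2\,\rd m .
$$
Together with \eqref{uu}, this proves (a) and (b).

To prove (c), note first that \eqref{tf} for $Y=-\G_j$ gives $\|\D_j^{1/2}\|_2^2=m(E)\le1$. Also $\D_j^{1/2}=\D^{1/2}S$ with $\|S\|\le1$, because $\D_j\le\D$. Put $\alpha=\|\G_ju\|_2$ and $\beta=\|\G_j'u\|_2$. Both numbers are finite by (b).

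For $Y=\G_jF\G_j$ we have
$$
Y'-Y=\G_j'(F'-F)\G_j'-\D_jF\G_j'-\G_jF\D_j .
$$
All three terms are of trace class. Here $y_+=0$ and $y_-=(2+\e)^{-1}$, so $\trace(Y'-Y)\le0$. By \eqref{uu},
$$
\beta^2\le\trace\big(\G_j'(F'-F)\G_j'\big)\le\big(\|\G_j'F\D_j^{1/2}\|_2+\|\G_jF\D_j^{1/2}\|_2\big)\|\D_j^{1/2}\|_2\le\beta+\alpha .
$$
Since $\D\le\G$, we also have
$$
\alpha\le\beta+\|\D_ju\|_2\le\beta+\|\D_j^{1/2}\|_2\,\|\D^{1/2}F\D^{1/2}\|\le\beta+1 .
$$
Hence $\beta^2\le2\beta+1$, so $\beta\le3$ and $\alpha\le4$. $\bl$

\medskip

Fix $N$ with $\kappa\log N\ge131$. For $0<\e\le1/N$ we define the test operators
$$
v_\e=u_\e-u_{N\e}=(N-1)\,\e F_{N\e}u_\e .
$$

\begin{lem}\label{v}
The operators $v_\e$ have the following properties:

{\rm(a)} $\|gv_\e\|_2\le2\e^{-1/2}\|g\|_{L^2(E)}$ for $g\in L^\infty(E)$, and $\|\G v_\e\|_2\le N\e^{1/2}$;

{\rm(b)} $\|\G_jv_\e\|_2\le8$ and $\trace(v_\e^*Zv_\e)\ge1$;

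{\rm(c)} $\|\D^{1/2}U^nv_\e\|_2\to0$ as $\e\to0$, for each $n\in\mathbb Z$.
\end{lem}

\Pf Part (a) follows from Lemma \ref{u} and the inequality $\|\G F_{N\e}\|\le1$. The first estimate in (b) follows from Lemma \ref{u}(c).

Let $E_\G$ be the spectral measure of $\G$, and define a finite measure on $[0,2]$ by $\nu(\cdot)=\|E_\G(\cdot)\D^{1/2}\|_2^2$. Lemma \ref{u}(b) says that
\begin{equation}\label{nu}
\kappa\le\int\frac{\delta\,\rd\nu(t)}{(\delta+t)^2}\le1,\qquad0<\delta\le1 .
\end{equation}
We have $v_\e=k(\G)\D^{1/2}$, where
$$
k(t)=\frac1{\e+t}-\frac1{N\e+t}=\int_\e^{N\e}\frac{\rd\delta}{(\delta+t)^2}.
$$
By \eqref{nu}, $\int k\,\rd\nu\ge\kappa\log N$. Moreover,
$$
k(t)-tk(t)^2=k(t)\Big(\frac\e{\e+t}+\frac t{N\e+t}\Big)\le\frac\e{(\e+t)^2}+\frac{N\e}{(N\e+t)^2}.
$$
Using \eqref{nu} again, we get
$$
\trace(v_\e^*\G v_\e)=\int tk(t)^2\,\rd\nu(t)\ge\kappa\log N-2\ge129 .
$$
Subtracting $\|\G_1v_\e\|_2^2+\|\G_2v_\e\|_2^2\le128$ completes the proof of (b).

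By (A), $\G^{1/2}U^n=S_n\G^{1/2}$ for a bounded operator $S_n$. Put $H_\e=\e^{1/2}\G^{1/2}F_{N\e}$. By the spectral theorem, these self-adjoint contractions tend strongly to zero as $\e\to0$. Condition (B) and Lemma \ref{u}(b) give
$$
\|\D^{1/2}U^nv_\e\|_2\le\|C^{1/2}S_n\G^{1/2}v_\e\|_2\le N\|C^{1/2}S_nH_\e\|\,\|\e^{1/2}u_\e\|_2\le N\|C^{1/2}S_nH_\e\| .
$$
The right-hand side tends to zero because $C^{1/2}S_n$ is compact. $\bl$

\section{\bf Critical operators are projections}\label{contr}

\begin{thm}\label{critical}
Every critical operator is an orthogonal projection.
\end{thm}

\Pf It suffices to derive a contradiction from (H). For Hilbert--Schmidt operators $a$ and $b$ on $L^2(E)$, put
$$
\gamma(a,b)=\trace(b^*\G a),\qquad\gamma(a)=\gamma(a,a),\qquad z(a)=\trace(a^*Za).
$$
Then $\gamma^{1/2}$ and $z^{1/2}$ are seminorms and $z\le\gamma$. By (A), $\gamma(U^na)\le c^{-|n|}\gamma(a)$. Applying (C) to the images under $a$ of an orthonormal basis and summing, we obtain
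\begin{equation}\label{C2}
\gamma(\theta_ta)+\int_0^tz(\theta_sa)\,\rd s\le\gamma(a),\qquad t\ge0.
\end{equation}
Below, $v=v_\e$ and $o(1)$ refers to $\e\to0$. By Lemma \ref{v}(a),
\begin{equation}\label{uniform}
|\gamma(gv,v)|\le\|gv\|_2\|\G v\|_2\le2N\|g\|_{L^2(E)},\qquad g\in L^\infty(E).
\end{equation}
In particular, $\gamma(v)\le2N$.

We claim that for each $s\ge0$,
\begin{equation}\label{claim}
\liminf_{\e\to0}z(\theta_sv_\e)\ge1 .
\end{equation}
Write $\theta=\theta_s$ and let $0<\eta<1/(4N)$. Extending $\theta$ by zero and taking a Fej\'er mean, we find a trigonometric polynomial $p$ with $|p|\le1$ and $\|\theta-p\|_{L^2(E)}\le\eta$. Then
\begin{equation}\label{p}
\|1-\bar p\theta\|_{L^2(E)}\le\eta,\qquad\big\|1-|p|^2\big\|_{L^2(E)}\le2\eta .
\end{equation}

Let $a$ be $\theta v$ or $pv$. In both cases $\gamma(U^ka)$ is bounded in $\e$ for each $k$. By Lemma \ref{v}(c), for all integers $k$ and $l$,
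\begin{align*}
\big|\gamma(U^ka,U^lv)-\gamma(U^{k+1}a,U^{l+1}v)\big|&=\big|\trace\big((U^lv)^*\D U^ka\big)\big|\\
&\le\gamma(U^ka)^{1/2}\|\D^{1/2}U^lv\|_2=o(1).
\end{align*}
Hence $\gamma(a,U^nv)=\gamma(U^{-n}a,v)+o(1)$ for each $n$, and so $\gamma(a,pv)=\gamma(\bar pa,v)+o(1)$. In view of \eqref{uniform} and \eqref{p},
\begin{equation}\label{two}
|\gamma(\theta v,pv)-\gamma(v)|\le2N\eta+o(1),\qquad|\gamma(pv)-\gamma(v)|\le4N\eta+o(1).
\end{equation}
Since $\gamma(\theta v)\le\gamma(v)$ by \eqref{C2}, it follows that
\begin{equation}\label{close}
z(\theta v-pv)\le\gamma(\theta v-pv)\le8N\eta+o(1).
\end{equation}

Next, $\G_jU-U\G_j=-U\D_j$. So $\G_jp-p\G_j$ is a finite linear combination of operators $U^k\D_jU^l$. We have $\|\D_jU^lv\|_2\le\|\D^{1/2}U^lv\|_2=o(1)$, and therefore $\|\G_jpv\|_2\le\|\G_jv\|_2+o(1)$. By \eqref{two} and Lemma \ref{v}(b),
$$
z(pv)=\gamma(pv)-\sum_j\|\G_jpv\|_2^2\ge z(v)-4N\eta-o(1)\ge1-4N\eta-o(1).
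$$
Combining this with \eqref{close}, we get
$$
\liminf_{\e\to0}z(\theta v)^{1/2}\ge(1-4N\eta)^{1/2}-(8N\eta)^{1/2}.
$$
Letting $\eta\to0$ proves \eqref{claim}.

By \eqref{C2}, $\int_0^tz(\theta_sv_\e)\,\rd s\le2N$ for all $t\ge0$. Let $\e\to0$ along a sequence. Fatou's lemma and \eqref{claim} give $t\le2N$ for all $t\ge0$, which is absurd. $\bl$

\section{\bf Bi-invariant subspaces}\label{bi}

We use Edelstein's theorem on farthest points \cite{Ed}:

\medskip

{\it Let $\X$ be a nonempty closed bounded subset of a uniformly convex Banach space. Then the points $y$ for which $\sup_{x\in\X}\|x-y\|$ is attained form a dense set.}

\begin{thm}\label{hull}
Let $T\in\EU$ and $e\in\h$. Then $\X_e$ is contained in the closed convex hull of
$$
\X_e^0=\{P_\LL e:~\LL\text{ is a bi-invariant subspace of }T\}.
$$
In particular, if $P_n$ are orthogonal projections on $\h$ with $\|(I-P_n)T^{\pm1}P_n\|\to0$, then every weak limit point of $\{P_ne\}$ lies in this closed convex hull.
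\end{thm}

\Pf We have $\X_e^0\subset\X_e$. By Theorems \ref{variation} and \ref{critical}, a point of $\X_e$ that is farthest from some $y$ belongs to $\X_e^0$. By Lemma \ref{ultra} and Edelstein's theorem,
$$
\sup_{x\in\X_e}\|x-y\|^2=\sup_{x\in\X_e^0}\|x-y\|^2
$$
for a dense set of $y$, and by continuity for all $y$. Take $y=-\lambda g$, subtract $\lambda^2\|g\|^2$, divide by $2\lambda$, and let $\lambda\to+\infty$. We find that $\re(x,g)$ has the same supremum over both sets, for every $g\in\h$. The first assertion now follows from the Hahn--Banach theorem, and the second from Lemma \ref{ultra}. $\bl$

\begin{thm}\label{main}
Let $T$ be an invertible contraction on $\h$ such that $I-T^*T$ is compact. If $\dim\h>1$, then $T$ has a nontrivial bi-invariant subspace. Moreover, there is a chain of bi-invariant subspaces that is maximal among all chains of subspaces of $\h$.
\end{thm}

\Pf The first assertion is clear if $\dim\h<\infty$, and it follows from the spectral theorem if $T$ is unitary. Otherwise, Lemma \ref{nonscalar} gives $Q\in\Q(T)$ and $e\in\h$ with $Qe\notin\mathbb Ce$. By Theorem \ref{hull}, $\X_e^0\ne\{0,e\}$, so $T$ has a nontrivial bi-invariant subspace.

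By Zorn's lemma, choose a chain that is maximal among chains of bi-invariant subspaces. It contains $\{0\}$ and $\h$, and it is closed under intersections and closed spans. Let $\LL_1\subset\LL_2$ be two consecutive members. The compression $T_0$ of $T$ to $\LL_2\ominus\LL_1$ belongs to $\EU$, since $T_0^*$ is the restriction of $(T|\LL_2)^*$ to a bi-invariant subspace. If $\LL_0$ is bi-invariant for $T_0$, then $\LL_1\oplus\LL_0$ is bi-invariant for $T$. By the first assertion and maximality, $\dim(\LL_2\ominus\LL_1)=1$. A complete chain all of whose gaps are one-dimensional is a maximal chain of subspaces. $\bl$

\begin{cor}\label{sign}
Let $T$ be a bounded operator on $\h$, $\dim\h>1$. If $I-T^*T$ is compact and is either positive or negative semidefinite, then $T$ has a nontrivial invariant subspace.
\end{cor}

\Pf The range of $T$ is closed. If $T$ is not invertible, then either it has an eigenvector or its range is a nontrivial invariant subspace. If $T$ is invertible, then $T$ or $T^{-1}$ belongs to $\EU$, and Theorem \ref{main} applies. $\bl$

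\section{\bf Relatively compact dissipative perturbations}\label{rel}

{\bf Definition.} Let $A$ be a self-adjoint operator, possibly unbounded. An operator $K$ defined on ${\rm Dom}(A)$ is a {\it relatively compact dissipative perturbation} of $A$ if $K(A+\ri I)^{-1}$ is compact and $\im(Kx,x)\ge0$ for all $x\in{\rm Dom}(A)$.

\begin{thm}\label{relcomp}
Let $K$ be a relatively compact dissipative perturbation of a self-adjoint operator $A$, and let $L=A+K$. Then there is a maximal chain of subspaces, each of which is invariant under $(L-zI)^{-1}$ for every $z$ in the resolvent set of $L$. If $A$ is bounded, these subspaces are invariant under $L$.
\end{thm}

\Pf As $\lambda\to+\infty$, the operators $(A+\ri I)(A\pm\ri\lambda I)^{-1}$ and their adjoints tend strongly to zero. Hence $\|K(A\pm\ri\lambda I)^{-1}\|<1$ for some $\lambda>0$. For nonreal $z$,
\begin{equation}\label{fact}
L-zI=\big(I+K(A-zI)^{-1}\big)(A-zI).
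\end{equation}
So the operators $L\pm\ri\lambda I$ are invertible, and their inverses are compact perturbations of $(A\pm\ri\lambda I)^{-1}$. Consider the Cayley transform
$$
T=(L-\ri\lambda I)(L+\ri\lambda I)^{-1}=I-2\ri\lambda(L+\ri\lambda I)^{-1},\qquad T^{-1}=I+2\ri\lambda(L-\ri\lambda I)^{-1}.
$$
It is a compact perturbation of a unitary operator. It is also a contraction, because
$$
\|(L+\ri\lambda I)x\|^2-\|(L-\ri\lambda I)x\|^2=4\lambda\im(Kx,x)\ge0 .
$$
Thus $T\in\EU$.

Let $\LL$ be a member of the chain given by Theorem \ref{main}. It is invariant under $(L\pm\ri\lambda I)^{-1}$. By the Neumann series, the analytic function $(I-P_\LL)(L-zI)^{-1}P_\LL$ vanishes near $\pm\ri\lambda$. By \eqref{fact} and the analytic Fredholm theorem, the spectrum of $L$ is discrete in each open half-plane. So this function vanishes at all nonreal points of the resolvent set, and by continuity at its real points too. If $A$ is bounded, then so is $L$, and expanding the resolvent at infinity gives $L\LL\subset\LL$. $\bl$

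\section{\bf Examples and concluding remarks}\label{ex}

{\bf Example 1.} Let $L=-\nabla^2+W_0+\ri W$ on $L^2(\mathbb R^d)$. Suppose that $W_0$ and $W$ are bounded real functions, $W\ge0$, and $W(x)\to0$ as $|x|\to\infty$. Theorem \ref{relcomp} applies with $A=-\nabla^2+W_0$, however slowly $W$ decays.

\medskip

{\bf Example 2.} Invariant subspaces of Toeplitz operators were studied by Peller \cite{Pe1}. Let $u$ be a unimodular function in $H^\infty+C(\T)$. The Toeplitz operator $T_u$ satisfies $I-T_u^*T_u=H_u^*H_u$, and the Hankel operator $H_u$ is compact by Hartman's theorem (see \cite{Pe2}). By Corollary \ref{sign}, $T_u$ has a nontrivial invariant subspace. If $T_u$ is invertible, it has a maximal chain of bi-invariant subspaces.

\medskip

{\bf Example 3.} Let $W_n$, $n\in\mathbb Z$, be positive definite $d\times d$ matrices such that $W_{n+1}\le W_n$ and $W_n^{-1/2}W_{n+1}W_n^{-1/2}\to I$ as $|n|\to\infty$. Consider the space of $\mathbb C^d$-valued sequences with $\sum_n(W_nx_n,x_n)<\infty$. The right shift on it belongs to $\EU$. Hence this space has a maximal chain of subspaces invariant under translations in both directions. For $d=1$ compare \cite{EV}, where such subspaces are studied under regularity and growth conditions on the weight.

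\medskip

{\bf Remark 1.} Compactness cannot be replaced by smallness of the norm. If $S$ has no nontrivial invariant subspace \cite{Cl}, then neither has the dissipative operator $\e(S+\ri\|S\|I)$, for any $\e>0$.

\medskip

{\bf Remark 2.} The sign of $I-T^*T$ is essential for our argument, as it is the source of the trace class estimates in \S\,\ref{test}. We prove nothing about compact perturbations of indefinite sign, and we do not claim that the subspaces obtained are hyperinvariant.

\end{document}
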